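\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\om}{\underline{\omega}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}
\title[Algebraicity of values of singular currents]{Algebraicity of the values of some singular currents on compact Shimura surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Garcia evaluated certain singular $(1,1)$-currents on orthogonal Shimura varieties against theta lifts from $Sp_4$, and found a near central $L$-value multiplied by undetermined factors. We determine the value up to an algebraic number when the variety is a compact surface over $\Q$ and the current is the regulator of a higher Chow cycle built from Borcherds products on a fixed lattice. It is an algebraic multiple of $\pi L'(0)$, and it is non-zero for a suitable cycle. This answers a question of Ramakrishnan about products of Shimura curves, and gives Beilinson's regulator formula, up to $\Qb^\times$, for quaternionic Shimura surfaces.
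\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Background and main results}
In \cite{Ga1,Ga2}, Garcia studied the currents on a Shimura variety of orthogonal type given by integrating a Green function over a special divisor. Their span contains the currents $\log|f|\,\delta_Z$ with $Z$ special and $f$ a Borcherds product. The main theorem of \cite{Ga2} evaluates a regularized form of these currents on the theta lift of a cusp form on $Sp_4$. Under a multiplicity one hypothesis and other local hypotheses, the value is the product of a near central $L$-value, a regularized integral of the cusp form, and local zeta integrals.

The last two factors are left undetermined. So the formula does not show that the regulator of a higher Chow cycle is an algebraic multiple of the $L$-value, nor that any such regulator is non-zero. Both are needed for the problem that motivates \cite{Ga2}, namely Ramakrishnan's question \cite{Ra2} whether interesting higher Chow cycles on products of Shimura curves can be made from functions with divisors at CM points. We prove both statements for compact surfaces over $\Q$. Surfaces are the essential case, since in higher dimension $H^{1,1}$ is spanned by divisors \cite{BMM}.

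Let $(V,Q)$ be an anisotropic quadratic space over $\Q$ of signature $(2,2)$. Let $H=SO(V)$, let $\D$ be the space of oriented negative planes in $V_\R$, and put
\[
X_K=H(\Q)\backslash \D\times H(\A_f)/K .
\]
This projective surface is a finite quotient of the $GSpin$ variety of \cite{Ga2}. Each component of $\D$ is a product of two upper half planes, and the tangent bundle splits equivariantly as $\mathcal T_1\oplus\mathcal T_2$. Let $\mathcal H_K$ be the space of closed forms of type $\mathcal T_1^*\otimes\overline{\mathcal T_2^*}$, locally $a\,dz_1\wedge d\bar z_2$. These forms and their conjugates span $H^{1,1}(X_K)$ modulo the Chern classes of the $\mathcal T_j$ on the components.

An \emph{eigenform} is a non-zero $\alpha\in\mathcal H_K$ which is an eigenvector of the spherical Hecke algebras outside a finite set of places $S$. Let $t_p\in O_4(\C)$ be its Satake parameters, and let $L(s,\alpha)$ be its standard $L$-function, without gamma factors. The discriminant algebra $E$ of $V$ is $\Q\times\Q$ or a real quadratic field. By the Jacquet--Langlands correspondence, $L(s,\alpha)$ is the Rankin--Selberg or twisted Asai $L$-function of a cusp form of parallel weight two on $GL_2(\A_E)$. Hence $\alpha$ is tempered at all primes (Deligne, Blasius \cite{Bl}), and $L(s,\alpha)$ does not vanish at $s=1$ (Shahidi). The gamma factor is $\Gamma_\C(s)\Gamma_\C(s+1)$. If there is no pole at $s=1$, the functional equation gives a simple zero at $s=0$ and
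\begin{equation}\label{eq:L}
\mathsf L:=\pi^{-1}L^S(1,\alpha)\ \in\ \Qb^\times\cdot\pi L'(0,\alpha).
\end{equation}

We normalize $\alpha$ by its CM values. A positive definite rational plane $U\subset V$ determines CM points $[U^\perp,h]$, whose real tangent space has the rational structure $\operatorname{Hom}(U^\perp,U)$. Let $\Omega_U$ be a non-zero period of an elliptic curve over $\Qb$ with complex multiplication by $\Q(\sqrt{-\det U})$. We call $\alpha$ \emph{arithmetic} if, at every such point, its values on rational tangent vectors lie in $\Qb\cdot\Omega_U^4/\pi^2$.

In Section \ref{ss:cycles} we define \emph{Borcherds cycles} $\xi=\sum(Z_j,f_j)\in CH^2(X_K,1)_\Q$. They are defined over $\Q$, the $Z_j$ are special curves, and the divisors of the $f_j$ are supported at CM points. Put
\[
(r(\xi),\alpha)=\sum_j\int_{Z_j}\log|f_j|\,\alpha .
\]

\begin{theorem}\label{thm:main}
Let $\alpha\in\mathcal H_K$ be an eigenform such that $L(s,\alpha)$ is holomorphic at $s=1$.
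\begin{enumerate}
\item If $\alpha$ is arithmetic, then $(r(\xi),\alpha)\in\Qb\cdot\pi L'(0,\alpha)$ for every Borcherds cycle $\xi$.
\item If $\alpha$ is a theta lift from $Sp_4$, then $(r(\xi),\alpha)\neq0$ for some Borcherds cycle $\xi$.
\item If $1$ is not an eigenvalue of $t_p$ for some $p\notin S$, then $\alpha$ is a theta lift from $Sp_4$.
\item $\alpha$ is a linear combination of arithmetic eigenforms with the same $L$-function.
\end{enumerate}
\end{theorem}

The hypothesis at $s=1$ holds for the theta lift of any cuspidal representation $\Pi$, because $L^S(s,\Pi\otimes\chi_V)=\zeta^S(s)L^S(s,\alpha)$ has at most simple poles \cite{KR}. Thus, for surfaces over $\Q$, the theorem covers the theta lifts of \cite{Ga2} with no hypothesis at the finite places. By Proposition \ref{prop:CM}, such a lift is arithmetic, up to a fixed power of $\pi$, when the cusp form is $\Qb$-rational in coherent cohomology.

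The next theorem treats the example of \cite[Theorem 1.2]{Ga2}, with level structure allowed.

\begin{theorem}\label{thm:curves}
Let $C=X_0^B(N)$ be the Shimura curve of an Eichler order in an indefinite division quaternion algebra $B$ over $\Q$. Let $\varpi_1,\varpi_2$ be eigendifferentials on $C$, defined over $\Qb$, with automorphic representations $\pi_1\not\cong\pi_2$. There is a cycle $\sum(Z_j,f_j)\in CH^2(C\times C,1)_\Q$, with the $Z_j$ supported on Hecke correspondences and the $\dv f_j$ supported at CM points, such that
\[
\frac1{2\pi i}\sum_j\int_{Z_j}\log|f_j|\,\varpi_1\wedge\overline{\varpi_2}\ \in\ \Qb^\times\cdot L'(0,\pi_1\times\pi_2).
\]
\end{theorem}

Theorem \ref{thm:asai} is the analogue for a real quadratic field $E$.

For modular curves, the formula of Theorem \ref{thm:curves} is due to Beilinson \cite{Be}, and for Hilbert modular surfaces the analogue is due to Ramakrishnan and Kings (see \cite{Ki}). These proofs use modular units, which do not exist on compact curves. Ramakrishnan \cite{Ra1} transferred Beilinson's classes to Shimura curves through an isogeny of Jacobians, which gives no description of the cycles. Ma \cite{Ma} built a complex of higher cycles from Borcherds products, and proposed using it to approach Beilinson's conjecture. Horawa and Prasanna \cite{HP} conjectured that regulators govern rationality in $H^1$ of Siegel threefolds. They verified this for generic lifts of Hilbert modular forms, starting from Ramakrishnan's classes. Our argument runs in the opposite direction.

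The proof has three steps. The theta lift of $\alpha$ defines a class in $H^1$ of a Siegel threefold, and we first show that this class is $\mathsf L$ times a rational class. Testing arithmeticity of theta lifts at CM points is an idea of Shimura, and Harris and Kudla \cite{HK} studied arithmeticity for this dual pair. We also use the holomorphic $2$-forms given by binary theta series, studied by Weissauer \cite{We}. Next we express the regulator as a residue attached to the class, by a Stokes argument modelled on \cite{BF}. Finally we show that these residues detect the class. This uses the Fourier--Jacobi method of Zhang \cite{Zh} and the convergence theorem of Bruinier and Raum \cite{Br,Rau}.

We fall short of the full conjecture of Beilinson in several ways. The algebraic factor is not shown to lie in the coefficient field, and we prove nothing about integrality or about the rank of motivic cohomology. Part (1) concerns cycles whose boundary cancels under $GL_2(\Z)$, which is stronger than cancelling on $X_K$. Over a totally real field of degree $d>1$ the conjecture involves a $d\times d$ determinant, which our method does not reach.

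\subsection{Outline of the paper}
Section \ref{ss:cycles} constructs the cycles and Section \ref{ss:theta} the theta lift. Sections \ref{ss:rallis}--\ref{ss:rational} prove that the lift is rational after division by $\mathsf L$. The residue formula is in Section \ref{ss:residue}, and the proof of Theorem \ref{thm:main} in Section \ref{ss:proof}. Section \ref{s:examples} treats the two kinds of surfaces.

\subsection{Notation}
\begin{itemize}
\item We fix $\Qb\subset\C$. \emph{Rational} cohomology classes and maps are those defined over $\Qb$. We write $[G]=G(\Q)\backslash G(\A)$.
\item We have $Q(x)=\frac12(x,x)$, and $T(x)=\frac12((x_a,x_b))$ for $x=(x_1,x_2)\in V^2$. For $z\in\D$ we put $R(x)=-T(x_z)\geq0$, where $x_z$ is the projection to $z$. The quadratic character $\chi_V$ of $E$ is even.
\item A point of the Siegel half space $\HH_2$ is $\tau=\left(\begin{smallmatrix}\tau_1&\tau_{12}\\ \tau_{12}&\tau_2\end{smallmatrix}\right)$. We put $y=\operatorname{Im}\tau$, $q^T=e^{2\pi i\tr T\tau}$ and $q_a=e^{2\pi i\tau_a}$.
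\item $X_K$ is a finite union of quotients $\Gamma\backslash\D$, each with its own lattice in a fixed genus. Lattice sums are taken on each quotient. The measure $d\mathrm{vol}$ comes from the metric of curvature $-1$ on each half plane.
\item $Y_N$ is a smooth projective toroidal compactification of $\Gamma(N)\backslash\HH_2$ over $\Qb$, with boundary $\partial Y$ and Hodge line bundle $\om$. The Weil representation is $\omega$.
\end{itemize}

\section{Pairing regulators and forms}

\subsection{Borcherds cycles}\label{ss:cycles}
Fix an even lattice $\Lambda\subset V$ and put $\Delta=\Lambda'/\Lambda$. Assume that $K$ is neat, preserves $\hat\Lambda$ and acts trivially on $\Delta$. If $x$ spans a positive definite subspace, let $Z_x=\Gamma_x\backslash\D_x$ be the corresponding special cycle.

Let $\mathcal F$ be the $\Q$-vector space generated by symbols $[T,\lambda]$, with $T\in Sym_2(\Q)$ positive semidefinite and $\lambda\in\Delta^2$. The relations are
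\[
[{}^taTa,\lambda a]=[T,\lambda]\quad(a\in GL_2(\Z)),
\]
and $[T,\lambda]=0$ unless $T-T(\lambda)$ is half-integral. A linear form $b$ on $\mathcal F$ is the same as a symmetric formal series $\sum b[T,\lambda]q^T\mathfrak e_\lambda$.

Let $\mu\in\Delta$ and $m\geq0$ with $m\equiv Q(\mu)\bmod\Z$. For $m>0$, consider the even lattice
\[
M=\{(v,n)\in V\oplus\Z: v\in\Lambda+n\mu\},\qquad Q(v,n)=Q(v)-mn^2,
\]
as in \cite{Wi}, and put $\Delta_{m,\mu}=M'/M$. An element $\gamma$ of this group is represented by $(v,r/2m)$, with $v\in\Lambda'$ and $r\equiv(v,\mu)\bmod\Z$. For $D\geq0$, the symbol
\[
[D,\gamma]=\left[\begin{pmatrix}m&r/2\\ r/2&D+r^2/4m\end{pmatrix},(\mu,v)\right]
\]
depends only on $D$ and $\gamma$. For $m=0$ put $\Delta_{0,\mu}=\Delta$ and $[D,\gamma]=[\diag(0,D),(\mu,\gamma)]$.

The series $b_{m,\mu}=\sum b[D,\gamma]q_2^D\mathfrak e_\gamma$ is the theta decomposition of the $(m,\mu)$-th Fourier--Jacobi coefficient of $b$. That coefficient transforms as a Jacobi form of weight $2$ exactly when $b_{m,\mu}$ is modular for the Weil representation of $\Delta_{m,\mu}$, of weight $3/2$ (weight $2$ if $m=0$).

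Let $\mathcal W_{m,\mu}$ be the space of weakly holomorphic forms with coefficients in $\Q$ for the dual representation, of weight $1/2$ (weight $0$ if $m=0$). We use the following form of Serre duality \cite[Theorem 3.1]{Bo2}, \cite{Mc}.
\begin{enumerate}
\item[(D)] A formal Laurent series $f$ is a weakly holomorphic form of weight $3/2$ (resp.\ $2$) if and only if $\langle\phi,f\rangle$ has constant term zero for all $\phi\in\mathcal W_{m,\mu}$.
\end{enumerate}
For $\phi=\sum c(n,\gamma)q_2^n\mathfrak e_\gamma\in\mathcal W_{m,\mu}$ put
\[
\partial\phi=\sum_{D\geq0,\ \gamma}c(-D,\gamma)[D,\gamma]\in\mathcal F .
\]
A \emph{Borcherds datum} is a finite family $(\phi_{m,\mu})$ with $\sum\partial\phi_{m,\mu}=0$.

Let $m>0$, $\phi\in\mathcal W_{m,\mu}$, and $x_1\in\Lambda+\mu$ with $Q(x_1)=m$. The vector $(x_1,1)\in M$ is primitive isotropic, and its orthogonal complement modulo itself is $\Lambda\cap x_1^\perp$. So $\phi$ descends to a form for $\Lambda\cap x_1^\perp$ \cite[Theorem 5.3]{Bo1}. The regularized theta lift of that form is the function
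\begin{equation}\label{eq:G}
G_{x_1}(\phi)=\int^{\rm reg}_{SL_2(\Z)\backslash\HH}\ \sum_{x_2\in\Lambda'/\Z x_1}\phi_{[x_2]}(\tau_2)\,q_2^{\det T(x)/m}e^{-4\pi y_2R_{22}(x)}\,\frac{d\!\operatorname{Re}\tau_2\,dy_2}{y_2}
\end{equation}
on $Z_{x_1}$, where $[x_2]$ is the class of $(x_2,(x_1,x_2)/2m)$.

By \cite[Theorem 13.3]{Bo1} and \cite[Theorem A]{HMP}, after multiplying $\phi$ by an integer we have $G_{x_1}(\phi)=-\log\|\Psi_{x_1}\|^2$. Here $\Psi_{x_1}$ is a rational section of a power $\mathcal L^{w(x_1)}$ of the tautological bundle, and these sections are defined over $\Q$. The divisor and the weight are given by the principal part and the constant term. Similarly, $\phi_{0,0}$ gives a Borcherds product $\Psi_0$ on $X_K$. Put
\[
I(\phi)=\sum_{x_1\bmod\Gamma}\int_{Z_{x_1}}G_{x_1}(\phi)\,\alpha\quad(m>0),\qquad I(\phi)=0\quad(m=0).
\]

\begin{lemma}\label{lem:cycle}
A Borcherds datum gives a class $\xi\in CH^2(X_K,1)_\Q$, supported on special curves and formed from functions with CM divisors. For all $\alpha\in\mathcal H_K$ we have $(r(\xi),\alpha)=-\frac12\sum I(\phi_{m,\mu})$.
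\end{lemma}

\begin{proof}
Send $[T,\lambda]$ to $\sum Z_x$, the sum over $x\in\lambda+\Lambda^2$ modulo $\Gamma$ with $T(x)=T$. This cycle has codimension $\operatorname{rank}T$, and the map is well defined on $\mathcal F$. Apply it to $\sum\partial\phi_{m,\mu}=0$. In codimensions two, one and zero we obtain
\[
\sum\dv\Psi_{x_1}=0,\qquad \sum w(x_1)Z_{x_1}+\dv\Psi_0=0,\qquad \Psi_0\text{ has weight }0 .
\]
The constant $\mathfrak e_0$ is not modular of weight $2$. So (D) provides a Borcherds product on $X_K$ of non-zero weight. Let $s$ be a rational power of it of weight one. For a curve $Z$, let $\{\Psi_0,s\}_Z=(s^{v_Z(\Psi_0)}\Psi_0^{-v_Z(s)})|_Z$ be the tame symbol, and put
\[
\xi=\sum(Z_{x_1},\Psi_{x_1})+\sum_Z(Z,\{\Psi_0,s\}_Z).
\]
The total weight on each curve is zero. The divisors of the tame symbols add up to zero, and they are supported where special curves cross. So $\xi$ is a cycle of the stated kind.

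By the Poincar\'e--Lelong formula, $\sum_Z\log\|\{\Psi_0,s\}_Z\|\,\delta_Z$ equals $\pm\log|\Psi_0|\,c_1(\mathcal L)$ modulo $\operatorname{im}\partial+\operatorname{im}\bar\partial$. Since $\alpha$ is closed and $c_1(\mathcal L)\wedge\alpha=0$ pointwise, the tame symbols contribute nothing to $(r(\xi),\alpha)$.
\end{proof}

A \emph{Borcherds cycle} on a general $X_K$ is the direct image of such a class, for any $\Lambda$ and any sufficiently small level.

\subsection{Theta lifts valued in $(0,1)$-forms}\label{ss:theta}
From now on $\alpha$ is as in Theorem \ref{thm:main}. Fix a CM point $z_0\in\D$. Evaluating $\alpha$ on a $\Qb$-rational generator of $\mathcal T_1\otimes\overline{\mathcal T_2}$ at $z_0$ gives a function $A$ on $[H]$. The group $SO(z_0^\perp)\times SO(z_0)$ acts on $A$ by a character $(\pm2,0)$.

Choose an orthonormal basis $e_1,e_2$ of $z_0^\perp$ with algebraic coordinates, and put $\varepsilon=e_1+ie_2$. For $h\in O(V)(\A)$ put $z=h_\infty z_0$ and $P(x)={}^t((x_1,h_\infty\varepsilon),(x_2,h_\infty\varepsilon))$. For $\varphi\in\mathcal S(V(\A_f)^2)$ define
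\begin{equation}\label{eq:Theta}
\Theta(\tau,h;\varphi)=\det y\sum_{x\in V^2}\varphi(h_f^{-1}x)\,P(x)\,{}^tP(x)\,e^{-4\pi\tr R(x)y}q^{T(x)} .
\end{equation}
We order $e_1,e_2$ so that $\Theta A$ is invariant under $SO(z_0^\perp)\times SO(z_0)$. This is the theta function of the Schwartz functions $\nu_{ab}=(x_a,\varepsilon)(x_b,\varepsilon)\varphi^0$, where $\varphi^0$ is the Gaussian. It has weight $Sym^2$ in $\tau$. Up to a constant, $\nu_{22}$ is a component of the form $\tilde\varphi^{1,1}$ of \cite{Ga2}.

For $F,F'$ of weight $Sym^2$, one of them cuspidal, put
\[
\langle F,F'\rangle=[Sp_4(\Z):\Gamma(N)]^{-1}\int_{\Gamma(N)\backslash\HH_2}\tr(Fy\overline{F'}y)\,\frac{d\!\operatorname{Re}\tau\,dy}{(\det y)^3}.
\]
We call $\alpha$ a \emph{theta lift} if $A(h)$ is a finite sum of functions $\langle F,\Theta(\cdot,h;\varphi)\rangle$ with $F$ cuspidal.

Call $h$ a \emph{CM element} if $h_\infty$ is algebraic and $z^\perp$ is a rational plane $U$. Such elements are dense. A function is \emph{arithmetic} if its value at each CM element lies in $\Qb\,\Omega_U^4/\pi^2$. For $A$, this is the condition of the introduction.

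We extend $A$ to $[O(V)]$ as follows. Shrink $K$ to a product, and let $S$ contain $\infty$ and the primes dividing $2|\Delta|$. Put $K'=\prod_{p\in S}K_p\times\prod_{p\notin S}O(\Lambda_p)$. Let $\iota\in O(V)(\R)$ be the reflection in a rational vector of $z_0$. Set $A(\gamma hk\iota^j)=A(h)$ for $\gamma\in O(V)(\Q)$, $h\in H(\A)$ and $k\in K'$, and set $A=0$ elsewhere. Taking determinants shows that this is well defined. The extension is arithmetic if $\alpha$ is.

Since $\alpha$ is closed, its coefficient $a$ is holomorphic in $z_1$ and antiholomorphic in $z_2$. Thus $A$ generates at infinity the representation $\sigma_\infty$ of $O(2,2)$ which extends $\mathcal D_2\boxtimes\mathcal D_{-2}\oplus\mathcal D_{-2}\boxtimes\mathcal D_2$ and whose lowest vectors are fixed by $\iota$. We use the following facts \cite{HK,Pr}, \cite[\S2.5]{Ga2}. The representation $\sigma_\infty$ lifts to $SL_2(\R)$. Its lift $\Pi_\infty$ to $Sp_4(\R)$ is the limit of discrete series with minimal $U(2)$-type $(2,0)$. This type has multiplicity one, and every type $(k_1,k_2)$ of $\Pi_\infty$ satisfies
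\begin{equation}\label{eq:types}
k_1\geq2,\qquad k_1-k_2\geq2 .
\end{equation}

Consider the cuspidal representations $\sigma$ of $O(V)(\A)$ with component $\sigma_\infty$ and with parameters $t_p$ for almost all $p$. Let $\mathcal A$ be the span of their vectors with the same archimedean type as $A$. Then $A\in\mathcal A$. For $A'\in\mathcal A$ put
\[
F_{A',\varphi}=\int_{[O(V)]}\Theta(\cdot,h;\varphi)A'(h)\,dh ,
\]
where $dh$ is the product of $d\mathrm{vol}$ and measures giving compact subgroups rational volume. If $\varphi$ is $K'$-invariant, then $F_{A,\varphi}$ is a positive rational multiple of $\int_{X_K}\Theta A\,d\mathrm{vol}$.

No such $\sigma$ lifts to $SL_2$. A non-zero lift would be cuspidal, and $L^S(s,\alpha)$ would be $\zeta^S(s)$ times a twisted adjoint $L$-function, which forces a pole at $s=1$. Hence the lift $\theta(\sigma)$ to $Sp_4$ is cuspidal. By M\oe glin's theorem \cite{Mo}, a non-zero cuspidal lift of an irreducible cuspidal representation is irreducible and lifts back to that representation. All the $\theta(\sigma)$ have the same tempered system $\mathfrak m$ of Hecke eigenvalues, and
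\begin{equation}\label{eq:pole}
L^S(s,\mathfrak m\otimes\chi_V)=\zeta^S(s)L^S(s,\alpha)\quad\text{has a simple pole at }s=1 .
\end{equation}

Write $F^\#$ for the adjugate of $F$. The map
\[
F\mapsto\eta(F)=\tr(y^{-1}F^\#y^{-1}\,d\bar\tau)
\]
identifies forms of weight $Sym^2$ with $\om^2$-valued $(0,1)$-forms. The forms $\bar\partial\eta(F)$ and $\bar\partial^*\eta(F)$ have $U(2)$-types $(1,-1)$ and $(2,2)$. By \eqref{eq:types}, $\eta(F_{A',\varphi})$ is therefore harmonic.

\subsection{An explicit inner product formula}\label{ss:rallis}

\begin{proposition}\label{prop:rallis}
Let $A'\in\mathcal A$, let $\varphi,\varphi'$ be pure tensors with algebraic values, and let $S$ be large. Put $\Xi=\prod_{p\in S,\,p<\infty}\Xi_p$, where
\[
(\Xi_pA')(h)=\int_{O(V)(\Q_p)}\langle\omega(h')\varphi_p,\varphi'_p\rangle A'(hh')\,dh'.
\]
Then, for some $c\in\Qb^\times$,
\[
\langle F_{A',\varphi},\Theta(\cdot,h;\varphi')\rangle=c\,\pi^{-3}L^S(1,\alpha)\,(\Xi A')(h).
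\]
The operator $\Xi$ preserves arithmetic functions. If every $\sigma_p$ lifts to $Sp_4(\Q_p)$, then $\Xi$ is non-zero on $\sigma\cap\mathcal A$ for suitable $\varphi,\varphi'$.
\end{proposition}

\begin{proof}
We use the Rallis inner product formula \cite[Lemma 7.11]{GI}, \cite{GQT}. For $f,f'\in\sigma$ and Schwartz functions $\Phi,\Phi'$, with Tamagawa measure on $Sp_4$, it says that up to a factor in $\Q^\times$
\[
\langle\theta(f,\Phi),\theta(f',\Phi')\rangle=\frac{L^S(1,\sigma)}{\zeta^S(2)\zeta^S(4)}\int_{O(V)(\Q_S)}\langle\omega(h)\Phi,\Phi'\rangle\langle\sigma(h)f,f'\rangle\,dh .
\]
The integral converges absolutely because $\sigma$ is tempered. By M\oe glin's theorem, lifting $\theta(f,\Phi)$ back gives an element of $\sigma$. So the formula determines that element, and by linearity we get the stated identity up to a constant.

To find the constant we compute the archimedean integral. By Schur orthogonality for $U(2)$, it suffices to use $\nu_{12}$. Let $h\in SO(2,2)^0$ move the base points of the two half planes by distances $t_1,t_2$. It is then, up to rotations, a product of two commuting boosts of $V_\R$ with parameters $r_{1,2}=(t_1\mp t_2)/2$. In a hyperbolic plane, a boost with parameter $r$ has normalized matrix coefficient $1/\cosh r$ on the Gaussian, and $1/\cosh^2r$ on the Gaussian times the positive coordinate. Put $c_j=\cosh(t_j/2)$. The normalized coefficient of $(x,\varepsilon)\varphi^0\in\mathcal S(V_\R)$ is
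\[
\frac{\cosh r_1+\cosh r_2}{2(\cosh r_1\cosh r_2)^2}=\frac{c_1c_2}{(c_1^2+c_2^2-1)^2},
\]
and that of $\nu_{12}$ is its square. The coefficient of the lowest vector of $\sigma_\infty$ is $(c_1c_2)^{-2}$, and the radial measure on each half plane is $4\pi\,d(c_j^2)$. So the identity component contributes
\[
16\pi^2\|\nu_{12}\|^2\int_0^\infty\!\!\int_0^\infty\frac{du_1\,du_2}{(1+u_1+u_2)^4}=\frac{8\pi^2}{3}\|\nu_{12}\|^2 .
\]
This lies in $\Q^\times$, since $\|\nu_{12}\|^2\in\pi^{-2}\Q^\times$. The component of $\iota$ contributes the same amount. The other two components exchange the two summands of $\sigma_\infty$ and contribute zero. Finally, $\zeta(2)\zeta(4)\in\pi^6\Q$ and $Sp_4(\Z)\backslash\HH_2$ has volume $\pi^3/270$. This gives the factor $\pi^{-3}$.

The number $(\Xi_pA')(h)$ is the value at $s=1/2$ of the doubling zeta integral of a standard section. That integral is a rational function of $p^{-s}$. It is also a power series in $p^{-s}$ whose coefficients are finite $\Qb$-linear combinations of values $A'(hh')$ with $h'\in O(V)(\Q_p)$. If $A'$ is arithmetic and $h$ is a CM element, then $\pi^2\Omega_U^{-4}$ times the integral is therefore a rational function over $\Qb$. So $\Xi_pA'$ is arithmetic. The last assertion is \cite[Proposition 11.6]{GQT} at the finite places.
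\end{proof}

\subsection{Values at CM points}\label{ss:CM}
Put $H_c=\varinjlim_NH^1(Y_N,\om^2(-\partial Y))$. This is an admissible representation of $Sp_4(\A_f)$, defined over $\Qb$. By \cite{Ha1}, rapidly decreasing forms compute $H_c$, slowly increasing forms compute $H^1(Y_N,\om^2)$, and integration computes Serre duality. We write $[F]\in H_c$ for the class of a harmonic cusp form $\eta(F)$.

\begin{proposition}\label{prop:CM}
Let $h$ be a CM element with plane $U$, and let $\varphi$ have algebraic values. There is a rational linear form $\ell_{h,\varphi}$ on $H_c$ such that, for all harmonic cusp forms $F$,
\[
\langle F,\Theta(\cdot,h;\varphi)\rangle=(\Omega_U/\pi)^4\,\ell_{h,\varphi}([F]).
\]
\end{proposition}

\begin{proof}
Decomposing $V=U\oplus U^\perp$ writes $\Theta$ as a finite sum of terms $\det y\cdot\theta\,\overline\vartheta$. Here $\vartheta$ is a holomorphic theta series of weight $1$ for $(U^\perp,-Q)$, and
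\[
\theta=\sum_{x\in U^2}\varphi_U(x)\,P(x)\,{}^tP(x)\,q^{T(x)}
\]
is holomorphic of weight $Sym^2\otimes\det$. Both have algebraic Fourier coefficients.

Put $d^3\tau=d\tau_1d\tau_{12}d\tau_2$, and let $\varsigma$ be the contraction of $(2\pi i)^2d^3\tau$ with the vector field $\theta^\#$. It is a $\Gamma(N)$-invariant holomorphic $2$-form for some $N$, so it extends to $Y_N$ \cite{FP}. We claim that
\begin{equation}\label{eq:claim}
[\overline\varsigma]\in(\Omega_U^2/\pi)^2\,H^2(Y_N,\mathcal O)_{\Qb}.
\end{equation}

For $g\in Sp_4(\Q)$, the map $(\tau_1,\tau_2)\mapsto g\cdot\diag(\tau_1,\tau_2)$ induces a rational map over $\Qb$ from a product of compactified modular curves to $Y_N$. A holomorphic $2$-form killed by all these maps is zero. Indeed $Sp_4(\Q)$ is dense in $Sp_4(\R)$, and $U(2)$ acts irreducibly on the second exterior power of the tangent space. By Hodge symmetry, the pullbacks are jointly injective on $H^2(\mathcal O)$. So it suffices to check \eqref{eq:claim} after each pullback.

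Translation by $g$ replaces $\varphi_U$ by another Schwartz function with algebraic values. The pullback of $\varsigma$ is thus a sum of products $(2\pi if_1\,d\tau_1)\wedge(2\pi if_2\,d\tau_2)$, where
\[
f_j=\sum_{x\in U}\varphi_j(x)\,(x,h_\infty\varepsilon)\,q_j^{Q(x)}
\]
is a CM cusp form of weight $2$ with algebraic coefficients. By \cite{Sh1}, $2\pi if_j\,d\tau_j$ is a $\Qb$-linear combination of pullbacks of algebraic differentials $\varpi$ on elliptic curves over $\Qb$ with CM by $\Q(\sqrt{-\det U})$. On such a curve $\frac1{2\pi i}\int\varpi\wedge\overline\varpi\in\Qb^\times\Omega_U^2/\pi$. So $[\overline\varpi]$ is $\Omega_U^2/\pi$ times a rational class in $H^1(\mathcal O)$. This proves \eqref{eq:claim}.

Since $y^{-1}F^\#y^{-1}=(\det y)^{-2}(yFy)^\#$, we have
\[
\eta(F)\wedge\vartheta\,\overline\varsigma=(2\pi i)^2(\det y)^{-2}\tr(Fy\overline\theta y)\,\vartheta\,d^3\bar\tau .
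\]
Hence $\langle F,\det y\cdot\theta\overline\vartheta\rangle$ is an algebraic multiple of
\[
\pi^{-2}\cdot\frac1{(2\pi i)^3}\int\eta(F)\wedge\vartheta\,\overline\varsigma\wedge(2\pi i)^3d^3\tau .
\]
The form $(2\pi i)^3d^3\tau$ defines the rational isomorphism $\om^3(-\partial Y)\cong K_{Y_N}$. So the last expression is $\pi^{-2}$ times the Serre pairing of $[F]$ with $\vartheta[\overline\varsigma]\in H^2(Y_N,\om)$. Now apply \eqref{eq:claim}.
\end{proof}

\subsection{Rationality of the theta lift}\label{ss:rational}
Let $H_c[\mathfrak m]$ be the generalized eigenspace of $\mathfrak m$. It is a rational subspace.

\begin{lemma}\label{lem:cusp}
The space $H_c[\mathfrak m]$ is the space of harmonic cusp forms with eigenvalues $\mathfrak m$. It injects into $\varinjlim H^1(Y_N,\om^2)$.
\end{lemma}

\begin{proof}
The kernel of $H_c\to\varinjlim H^1(Y_N,\om^2)$ is a quotient of $\varinjlim H^0(\partial Y,\om^2)$. This space consists of weight two forms on the boundary curves of the Satake compactification, and $Sp_4(\A_f)$ acts on it by induction from the Klingen parabolic. Its eigensystems therefore have standard $L$-function $L(s,\chi)L(s,\chi^{-1})L(s,f,\mathrm{Ad})$, with $\chi$ a Dirichlet character and $f$ an eigenform of weight two.

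If $f$ is Eisenstein, the eigensystem is not tempered. If $f$ is cuspidal, then $L(s,f,\mathrm{Ad}\otimes\chi_V)$ is finite and non-zero at $s=1$, because $\chi_V$ is even. The twist of the product by $\chi_V$ then has a pole of order $0$ or $2$. By \eqref{eq:pole}, $\mathfrak m$ does not occur in the kernel.

By \cite[Theorem 2.7]{Ha2}, harmonic cusp forms inject into $H^1(\om^2)$, and every class in the image of $H_c$ is represented by a square-integrable harmonic form. Residual representations of $Sp_4$ are not tempered at any place \cite{Kim}. So the forms with eigenvalues $\mathfrak m$ are cuspidal.
\end{proof}

\begin{proposition}\label{prop:rational}
If $\alpha$ is arithmetic and $\varphi$ has algebraic values, then $[F_{A,\varphi}]\in\mathsf L\cdot(H_c)_{\Qb}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:cusp}, $H_c[\mathfrak m]$ is semisimple. Its isotypic components are then rational, because $\Qb$ is algebraically closed. Let $W$ be the sum of the components of type $\theta(\sigma)_f$, with $\sigma$ as in Section \ref{ss:theta} and $\theta(\sigma)\neq0$. It contains $[F_{A,\varphi}]$. Propositions \ref{prop:rallis} and \ref{prop:CM} give
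\[
\ell_{h,\varphi'}([F_{A,\varphi}])\in(\pi/\Omega_U)^4\cdot\pi^{-3}L^S(1,\alpha)\cdot\Omega_U^4\pi^{-2}\cdot\Qb=\mathsf L\cdot\Qb .
\]
It remains to show that the $\ell_{h,\varphi'}$ are jointly injective on $W$. A form killed by all of them is orthogonal to every $\Theta(\cdot,h;\varphi')$, by density, and hence to every $F_{A',\varphi'}$. So it suffices to show that the $F_{A',\varphi'}$ span $W$.

Let $\Pi'$ be an irreducible cuspidal representation contributing to $W$, with $\Pi'_f\cong\theta(\sigma)_f$. By \eqref{eq:pole} and \cite[Theorem 7.2.5]{KR}, $\Pi'$ has a non-zero lift to $O(V')$ for some four-dimensional $V'$ with character $\chi_V$. By the conservation relation \cite{SZ}, a representation of $Sp_4(\Q_p)$ lifts to at most one four-dimensional space with a given character. So $V'_p\cong V_p$ for all primes $p$. The product formula for Hasse invariants then forces $V'_\R$ to have signature $(2,2)$, and so $V'\cong V$. By M\oe glin's theorem and Howe duality, $\Pi'=\theta(\sigma')$ with $\sigma'$ irreducible and $\sigma'_f\cong\sigma_f$.

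We next identify $\sigma'_\infty$. The representations $\Pi'_\infty$ and $\Pi_\infty$ have $\bar\partial$-cohomology with the same coefficients, so they have the same infinitesimal character \cite{Ha1}. Hence $\sigma'_\infty$ has that of the trivial representation. Being unitary, it is trivial or of type $\mathcal D_{\pm2}$ on each factor $SL_2(\R)$. A trivial factor contradicts strong approximation, as $\sigma_f$ is tempered.

This leaves four possibilities: $\sigma_\infty$, its conjugate $\sigma_\infty^c$ by a similitude with negative multiplier, and their twists by $\det$. The first two lift to $SL_2(\R)$. For $O(V)$, the conservation relation says that the ranks of first occurrence of a representation and of its twist by $\det$ add up to $4$. So the twists do not lift to $Sp_4(\R)$. The lift of $\sigma_\infty^c$ is $\overline{\Pi}_\infty$, which does not contain the type $(2,0)$, by \eqref{eq:types}. Thus $\sigma'_\infty\cong\sigma_\infty$ and $\Pi'_\infty\cong\Pi_\infty$.

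The harmonic forms in $\Pi'$ now form one copy of $\Pi'_f$. The $F_{A',\varphi'}$ with $A'\in\sigma'\cap\mathcal A$ span a subrepresentation of it, which is non-zero by Proposition \ref{prop:rallis}. So they span it.
\end{proof}

\subsection{A residue formula for the regulator}\label{ss:residue}
For $\lambda\in\Delta^2$ let $\varphi_\lambda$ be the characteristic function of $\lambda+\hat\Lambda^2$, and put
\[
\eta=\sum_\lambda\eta\Big(\int_{X_K}\Theta(\cdot,h;\varphi_\lambda)A(h)\,d\mathrm{vol}\Big)\mathfrak e_\lambda .
\]
This form has weight $2$ for $Sp_4(\Z)$. Its type is the Weil representation $\rho$ on $\C[\Delta^2]$, which is defined over $\Qb$ and trivial on some $\Gamma(N)$. By \eqref{eq:Theta}, $\eta=\sum_T\eta_T(y)q^T$ with
\begin{equation}\label{eq:eta}
\eta_T(y)=\frac1{\det y}\int_{X_K}\ \sum_{x\in(\Lambda')^2,\ T(x)=T}({}^tP'\,d\bar\tau\,P')\,e^{-4\pi\tr R(x)y}A\ d\mathrm{vol}\cdot\mathfrak e_x ,
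\end{equation}
where $P'={}^t(y_{12}P_1+y_2P_2,\ -y_1P_1-y_{12}P_2)$. Let $\eta^1,\eta^{12},\eta^2$ be the coefficients of $d\bar\tau_1,d\bar\tau_{12},d\bar\tau_2$.

\begin{lemma}\label{lem:est}
\begin{enumerate}
\item If $T$ is singular, then $\eta_T=0$.
\item Fix $T$. Then $\eta_T(ty)=O(t^{-2})$ as $t\to\infty$, locally uniformly in $y>0$. Also $\eta^1_T(\diag(y_1,y_2))=O(y_1^{-2})$, uniformly for $y_1\geq y_2\geq1$.
\item Fix $m>0$ and put $\eta_m=q_1^{-m}\sum_{T_{11}=m}\eta_Tq^T$. As $y_1\to\infty$, locally uniformly in $(\tau_{12},\tau_2)$, we have $\eta^1_m=O(y_1^{-2})$, $\eta_m^{12}=O(y_1^{-1})$ and
\[
\eta_m^2\longrightarrow\frac\kappa{y_2}\sum_{\substack{x_1\in\Lambda'\bmod\Gamma\\ Q(x_1)=m}}\int_{Z_{x_1}}\sum_{x_2\in\Lambda'}e^{-4\pi y_2R_{22}(x)}e^{2\pi i(x_1,x_2)\tau_{12}}q_2^{Q(x_2)}\,\alpha\cdot\mathfrak e_x .
\]
The constant $\kappa\in\Qb^\times$ is independent of $m$.
\end{enumerate}
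\end{lemma}

\begin{proof}
(1) As $V$ is anisotropic, $T(x)$ is singular only if $x_1$ and $x_2$ are linearly dependent. Then \eqref{eq:eta} reduces to Fourier coefficients of lifts of $A$ to $SL_2$, and these vanish.

(2) Let $T$ be non-singular, so that $T_{11}\neq0$ if it is represented. Let $z$ range over a compact fundamental set. By \eqref{eq:eta}, it suffices to prove for fixed $c>0$ that
\[
\int\sum_{T(x)=T}(1+|P|^2)\,e^{-c(y_1R_{11}+y_2R_{22})}\,d\mathrm{vol}=O((y_1y_2)^{-1})\qquad(y_1\geq y_2\geq1).
\]
The function $R_{11}+R_{22}$ has a zero for only finitely many $x$, and only if $T>0$. For these $x$, the functions $R_{11}$ and $R_{22}$ are squared norms of equations of two curves crossing transversally, which gives the bound. For all other $x$ we have $R_{11}+R_{22}\geq\epsilon$ for a fixed $\epsilon>0$, and so
\[
y_1R_{11}+y_2R_{22}\geq\tfrac12y_1R_{11}+\tfrac14\epsilon y_2+\tfrac14(R_{11}+R_{22}).
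\]
The last term makes the sum over $x_2$ uniformly bounded. The sum over $x_1$ of the integrals of $e^{-cy_1R_{11}/2}$ is $O(y_1^{-1})$.

(3) For $(\tau_{12},\tau_2)$ in a compact set and $y_1$ large, the sum over $x_2$ is bounded by a constant times $e^{-2\pi y_1R_{11}}$, apart from the explicit powers of $y_1$. So the integral concentrates along the curves $Z_{x_1}$ and gains a factor $y_1^{-1}$. The three coefficients of ${}^tP'd\bar\tau P'/\det y$ are $O(y_1^{-1})$, $O(1)$ and $y_1P_1^2/y_2+O(1)$. This gives the two bounds.

At distance $d$ from $\D_{x_1}$ we have $R_{11}=m\sinh^2(c_1d)$, with $c_1$ an algebraic constant. So the integral of $y_1e^{-4\pi y_1R_{11}}$ in the normal direction tends to $1/(4mc_1^2)$. The restriction of $\alpha$ to $\D_{x_1}$ is $c_2m^{-1}P_1^2A$ times the area form. Here $c_2$ is constant by $H(\R)$-equivariance, and evaluation at $z_0$ with $x_1=\sqrt{2m}\,e_1$ shows that $c_2\in\Qb^\times$. The limit follows by dominated convergence.
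\end{proof}

Let $E_4,E_6$ be the Siegel Eisenstein series of level one, with constant term $1$. As $y_1\to\infty$ they tend to the elliptic Eisenstein series in $\tau_2$, which vanish above $j=0$ and $j=1728$ respectively.

\begin{lemma}\label{lem:v}
For $n\in\{4,6\}$ there is a slowly increasing smooth form $v_n$, of weight $n+2$ and type $\rho$, with $\bar\partial v_n=E_n\eta$. The form
\[
k=E_6v_4-E_4v_6
\]
is holomorphic. If $\alpha$ is arithmetic, we can choose the $v_n$ so that the Fourier coefficients of $k$ lie in $\mathsf L\cdot\Qb$.
\end{lemma}

\begin{proof}
The bundle $\om$ is nef and big, and $\om^{n+2}(-\partial Y)=K_{Y_N}\otimes\om^{n-1}$. By Kawamata--Viehweg vanishing, $E_n[\eta]=0$. This gives $v_n$ at level $N$.

Suppose that $\alpha$ is arithmetic. By Proposition \ref{prop:rational}, $[\eta]/\mathsf L$ is represented by a rational \v Cech cocycle $(c_{ab})$ on an affine cover of $Y_N$. There are slowly increasing sections $s_a$ with $\bar\partial s_a=\eta$ and $s_a-s_b=\mathsf Lc_{ab}$. There are also rational holomorphic sections $d_{n,a}$ with $E_nc_{ab}=d_{n,a}-d_{n,b}$. Then $v_n=E_ns_a-\mathsf Ld_{n,a}$ is globally defined, and $k=\mathsf L(E_4d_{6,a}-E_6d_{4,a})$ is $\mathsf L$ times a rational section.

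In both cases, averaging over $Sp_4(\Z)/\Gamma(N)$ gives forms of type $\rho$.
\end{proof}

Put $J=k/(E_4E_6)$. Its formal expansion is symmetric and supported on $T\geq0$. The coefficients $J_{m,\mu}$ are meromorphic modular forms whose poles in $\HH$ lie above $j=0$ and $j=1728$. For $\phi\in\mathcal W_{m,\mu}$, the expression $2\pi i\langle\phi,J_{m,\mu}\rangle d\tau_2$ is a rational differential on the $j$-line. Let $\Res(\phi)$ be its residue at $j=0$.

\begin{proposition}\label{prop:residue}
There are a linear form $b:\mathcal F\to\C$ and a constant $\kappa'\in\Qb^\times$ such that, for all $(m,\mu)$ and all $\phi\in\mathcal W_{m,\mu}$,
\[
\kappa' I(\phi)=b(\partial\phi)+\Res(\phi).
\]
\end{proposition}

\begin{proof}
Put $u^{(n)}=v_n/E_n$. Away from the zeros of $E_n$ we have $\bar\partial u^{(n)}=\eta$, and $u^{(4)}-u^{(6)}=J$.

We first define $b$. When the least eigenvalue of $y$ is large, $E_4$ is close to $1$. There $u^{(4)}=\sum u_T(y)q^T$, and the partial derivatives of $u_T$ are $-2i$ times the coefficients of $\eta_T$. By Lemma \ref{lem:est}(2), the limit
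\[
b(T)=\lim_{t\to\infty}u_T(ty)
\]
exists and is independent of $y$. The independence makes $b$ symmetric under $GL_2(\Z)$. If $T$ is not positive semidefinite, choose $y$ with $\tr Ty<0$. Since $u^{(4)}$ grows polynomially, $u_T(ty)$ decays exponentially, and so $b(T)=0$. Thus $b$ is a linear form on $\mathcal F$. The second estimate in Lemma \ref{lem:est}(2) also gives
\begin{equation}\label{eq:iter}
\lim_{y_2\to\infty}\lim_{y_1\to\infty}u_T(\diag(y_1,y_2))=b(T).
\end{equation}

Now let $m>0$. If the elliptic series $E_n$ does not vanish at $\tau_2$, then $u^{(n)}$ is smooth for large $y_1$. Consider the coefficient of $q_1^m$ in its Fourier expansion in $\operatorname{Re}\tau_1$. Its derivative in $y_1$ is $-2i\eta^1_m=O(y_1^{-2})$, so it converges locally uniformly as $y_1\to\infty$. The Jacobi group translates $\tau_1$ by functions of $(\tau_{12},\tau_2)$, so the limit transforms as a Jacobi form. By Lemma \ref{lem:est}(3), the limit is holomorphic in $\tau_{12}$, and its derivative in $\bar\tau_2$ is $\lim\eta_m^2$. Let $u^{(n)}_{m,\mu}(\tau_2)$ be its theta decomposition.

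For $m=0$ define $u^{(n)}_{0,\mu}$ in the same way, restricting to $\tau_{12}=0$. It is holomorphic where defined, by Lemma \ref{lem:est}(1). In all cases $u^{(4)}_{m,\mu}-u^{(6)}_{m,\mu}=J_{m,\mu}$.

The form $g_n=\langle\phi,u^{(n)}_{m,\mu}\rangle d\tau_2$ is $SL_2(\Z)$-invariant. For $m=0$ it is closed. For $m>0$, Lemma \ref{lem:est}(3) shows that $dg_n$ is $2i\kappa$ times the integrand of \eqref{eq:G}, integrated against $\alpha$ over $\sum Z_{x_1}$. The terms with $x_2\in\Q x_1$ cancel, by Lemma \ref{lem:est}(1). The remaining terms of \eqref{eq:G} converge in $L^1(Z_{x_1})$ when the fundamental domain is truncated at height $t\to\infty$. Therefore
\[
2i\kappa\,I(\phi)=\lim_{t\to\infty}\int_{y_2\leq t}dg_4 .
\]
The form $g_4$ is singular only at $j=0$, where it is the sum of the smooth form $g_6$ and the meromorphic form $\langle\phi,J_{m,\mu}\rangle d\tau_2$. By Stokes' theorem,
\[
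\int_{y_2\leq t}dg_4=-\int_0^1\langle\phi,u^{(4)}_{m,\mu}\rangle(\theta+it)\,d\theta-\Res(\phi).
\]
By \eqref{eq:iter}, the integral on the right differs from $b(\partial\phi)$ by the part of $\int dg_4$ above height $t$, which tends to zero. The formula follows with $\kappa'=-2i\kappa$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:proof}
Pulling back $\alpha$, we may shrink $K$ freely.

\emph{Part (1).} For a Borcherds datum, the terms $b(\partial\phi_{m,\mu})$ add up to zero. Lemma \ref{lem:cycle} and Proposition \ref{prop:residue} give
\[
(r(\xi),\alpha)=-\frac1{2\kappa'}\sum_{m,\mu}\Res(\phi_{m,\mu}).
\]
Choose $k$ as in Lemma \ref{lem:v}. Then $2\pi i\,\mathsf L^{-1}\langle\phi,J_{m,\mu}\rangle d\tau_2$ is $dq_2/q_2$ times a Laurent series with algebraic coefficients. So it is a differential on the $j$-line defined over $\Qb$, and its residues are algebraic. We conclude by \eqref{eq:L}.

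\emph{Part (2).} Write $A=\sum_j\langle F_j,\Theta(\cdot,h;\varphi_j)\rangle$ on $[H]$, and shrink $K$ so that it fixes the $\varphi_j$. Then
\[
0<\int_{X_K}|A|^2\,d\mathrm{vol}=\sum_j\Big\langle F_j,\int_{X_K}\Theta(\cdot,h;\varphi_j)A\,d\mathrm{vol}\Big\rangle .
\]
So $\eta\neq0$ once $\Lambda$ is small enough. By Lemma \ref{lem:cusp}, its class in $H^1(Y_N,\om^2)$ is non-zero.

Suppose that $(r(\xi),\alpha)=0$ for all Borcherds data on $\Lambda$. Then $\kappa'I$ vanishes on $\ker\partial$, so $\kappa'I=b'\circ\partial$ for a linear form $b'$ on $\mathcal F$. The symmetric series $\beta=b-b'$ satisfies
\[
\beta(\partial\phi)=-\Res(\phi)\qquad\text{for all }\phi .
\]
Multiply $J_{m,\mu}$ by a polynomial in $j$ congruent to $1$ modulo a high power of $j$ and divisible by a high power of $j-1728$. The result $J'$ has the same polar part as $J_{m,\mu}$ above $j=0$, and no other poles in $\HH$. By the residue theorem, $\langle\phi,J'\rangle$ has constant term $-\Res(\phi)$. By (D), $\beta_{m,\mu}-J'$ is a weakly holomorphic modular form.

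Thus the Fourier--Jacobi coefficients of $\beta$ are meromorphic Jacobi forms with poles only above $j=0$. Those of $\beta-J$ have poles only above $j=1728$. Consider the symmetric series
\[
k_4=E_4\beta=k/E_6+E_4(\beta-J),\qquad k_6=E_6\beta-k/E_4=E_6(\beta-J).
\]
In each case, the first expression allows poles only above $j=0$ and the second only above $j=1728$. Both series are supported on $T\geq0$. So all their Fourier--Jacobi coefficients are holomorphic Jacobi forms.

A symmetric formal Fourier--Jacobi series of genus two, for a representation of $Sp_4(\Z)$ with congruence kernel, is the expansion of a Siegel modular form \cite{Br,Rau}. Hence $k_4$ and $k_6$ are holomorphic modular forms. They satisfy $E_6k_4-E_4k_6=k=E_6v_4-E_4v_6$, so
\[
u=\frac{v_4-k_4}{E_4}=\frac{v_6-k_6}{E_6}
\]
is a modular primitive of $\eta$ outside $\{E_4=E_6=0\}$. This set has codimension two \cite{Ig}. Locally $u$ differs from a smooth primitive by a holomorphic function, so it extends across the set. Thus $[\eta]$ vanishes on $\Gamma(N)\backslash\HH_2$. But restriction from $H^1(Y_N,\om^2)$ to this open set is injective, by the higher Koecher principle \cite{La}. This is a contradiction.

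\emph{Part (3).} Write $A=\sum A_j$ with $A_j\in\sigma_j\cap\mathcal A$ and $\sigma_j$ irreducible. Let $p$ be as in the statement. By Kudla's theorem on cuspidal supports \cite{Ku}, neither $\sigma_{j,p}$ nor $\sigma_{j,p}\otimes\det$ lifts to $SL_2(\Q_p)$. By the conservation relation, both lift to $Sp_4(\Q_p)$. The same relation shows that at every prime at least one of the two twists lifts to $Sp_4$.

Let $S_j$ be the finite set of primes at which $\sigma_j$ does not lift to $Sp_4$, with $p$ added if necessary to make $|S_j|$ even. Then $\mathrm{sgn}_j=\prod_{l\in S_j}\det_l$ is automorphic, and $\sigma'_j=\sigma_j\otimes\mathrm{sgn}_j$ lifts at every prime. By Proposition \ref{prop:rallis}, the theta lifts in $\sigma'_j\cap\mathcal A$ form a non-zero $O(V)(\A_f)$-stable subspace. By irreducibility, they fill this space. So $\mathrm{sgn}_jA_j$ is a theta lift. On $H(\A)$ we have $A=\sum\mathrm{sgn}_jA_j$, which proves the claim.

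\emph{Part (4).} By real approximation, there is $g\in GSO(V)(\Q)$ with negative multiplier. Define
\begin{equation}\label{eq:cg}
c_g:X_K\to X_{gKg^{-1}},\qquad[z,h]\mapsto[g(z^\perp),ghg^{-1}].
\end{equation}
We orient $z^\perp$ so that this diffeomorphism is holomorphic along $\mathcal T_1$ and antiholomorphic along $\mathcal T_2$. Then $c_g^*$ identifies the holomorphic $2$-forms with $\mathcal H_K$, and it commutes with almost all Hecke operators. The eigenspaces of holomorphic $2$-forms are defined over $\Qb$.

By Shimura's theorem on CM values \cite{Sh2}, an algebraic $2$-form takes values in $\Qb\,\Omega^4/\pi^2$ on rational tangent vectors at a CM point. Here $\Omega$ is the period for the imaginary quadratic field of the \emph{negative} plane. The map $c_g$ sends a CM point with positive plane $U$ to one with negative plane $gU$, and it preserves rational tangent vectors. So it pulls algebraic $2$-forms back to arithmetic forms. \qed

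\section{Examples: products of Shimura curves and quaternionic surfaces}\label{s:examples}

\subsection{Proof of Theorem \ref{thm:curves}}
Take $V=B$ with the reduced norm, and let $K$ be the image of the group of pairs of units of the adelic Eichler order with equal norms. Then $X_K=C\times C$, and the special curves are components of Hecke correspondences \cite[\S4]{Ga1}.

The form $\alpha=\varpi_1\wedge\overline{\varpi_2}$ is an eigenform with $L(s,\alpha)=L(s,\pi_1\times\pi_2)$. This function is entire, because the $\pi_j$ are self-dual and distinct. At a CM point both coordinates have complex multiplication by $\Q(\sqrt{-\det U})$. By \cite{Sh2}, each $\varpi_j$ takes values in $\Qb\,\Omega_U^2/\pi$ there. Since $\overline{\Omega_U}\in\Qb\,\Omega_U$, the form $\alpha$ is arithmetic.

The matrix $t_p$ has the eigenvalue $1$ exactly when $\pi_{1,p}\cong\pi_{2,p}$. By strong multiplicity one, this fails for some $p\notin S$. Parts (3) and (2) of Theorem \ref{thm:main} give a Borcherds cycle with non-zero regulator, and part (1) gives its value. \qed

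\subsection{Quaternionic Shimura surfaces}
Now let $E$ be a real quadratic field, so that $X_K$ is a Shimura surface for a division quaternion algebra over $E$. Let $c_g$ be as in \eqref{eq:cg}.

\begin{theorem}\label{thm:asai}
Let $\varpi$ be a holomorphic $2$-form on $X_{gKg^{-1}}$ which is a Hecke eigenform defined over $\Qb$. Let $L(s,\varpi)$ be its twisted Asai $L$-function. Assume that the associated Hilbert modular form is not a twist of its Galois conjugate. Then
\[
\frac1{2\pi i}\,(r(\xi),c_g^*\varpi)\in\Qb\cdot L'(0,\varpi)
\]
for every Borcherds cycle $\xi$ on $X_K$, and the left side is non-zero for some $\xi$.
\end{theorem}

\begin{proof}
The form $\alpha=c_g^*\varpi$ is arithmetic, by the proof of Theorem \ref{thm:main}(4). Let $\pi_E$ be the representation of $GL_2(\A_E)$ attached to it, and let $\pi_E'$ be its Galois conjugate. The product of $L(s,\alpha)$ and its twist by $\chi_V$ is a twisted Rankin--Selberg $L$-function of $\pi_E\times\pi_E'$, which is entire by assumption. Neither factor vanishes at $s=1$, so $L(s,\alpha)$ is holomorphic there.

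If $t_p$ has the eigenvalue $1$ at a split prime $p$, then $\mathrm{Ad}\,\pi_E$ and $\mathrm{Ad}\,\pi'_E$ agree above $p$. At inert primes they always agree. If they agreed almost everywhere, $\pi'_E$ would be a twist of $\pi_E$ \cite{Ra3}. So some $t_p$ does not have the eigenvalue $1$, and Theorem \ref{thm:main} applies.
\end{proof}

Up to a Hecke operator, $c_g$ is a partial complex conjugation. On the two-dimensional eigenspaces of complex conjugation in the Asai motive, the pairing $(a,a')\mapsto a\cup c_g^*a'$ is therefore a rational alternating form. So $(r(\xi),c_g^*\varpi)$ is the determinant of $r(\xi)$ and $\varpi$ in a Betti basis. This is the quantity that Beilinson's conjecture compares with $L'(0,\varpi)$.

\end{document}
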